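\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\DD}{\mathcal D}
\newcommand{\CC}{\mathcal C}
\newcommand{\RR}{\mathcal R}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}

\begin{document}
\title[Vortex resolution for the Ginzburg--Landau heat flow]{Vortex resolution and the $\sqrt{t/\ln t}$ law for the Ginzburg--Landau heat flow in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the large time behavior of complex valued solutions of
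\[
u_t=\Delta u+(1-|u|^2)u\quad\text{in }\R^2\times(0,\infty).
\]
The initial value has any degree $d$, any size and no symmetry; its energy relative to $e^{id\theta}$ is assumed to have a logarithmic moment. We prove that the solution resolves, with no exceptional times, into finitely many steady vortices. Their positions, divided by $\sqrt{8t/\ln t}$, approach the equilibria of a confined Coulomb system. We also show that complete splitting into $|d|$ simple vortices occurs and is stable.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and main results}

The Ginzburg--Landau heat flow
\begin{equation}\label{GL}
\begin{cases}
u_t=\Delta u+(1-|u|^2)u&\text{in }\R^2\times(0,\infty),\\
u(x,0)=u_0(x)\in\mathbb C&\text{in }\R^2
\end{cases}
\end{equation}
is the basic model for the relaxation of point defects. Formally it is the gradient flow of
\[
E(u)=\int_{\R^2}e,\qquad e=\tfrac12|\nabla u|^2+\tfrac14(1-|u|^2)^2 .
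\]
By a \emph{steady state} we mean a bounded time independent solution $U$ with $1-|U|^2\in L^2$. Brezis, Merle and Rivi\`ere \cite{BMR} proved that $|U|\to1$ at infinity and that
\begin{equation}\label{BMR}
\int_{\R^2}(1-|U|^2)^2=2\pi(\deg U)^2 ,
\end{equation}
where $\deg U$ is the degree on large circles. Mironescu \cite{Mi} proved that a steady state of degree one is, up to a translation and a constant phase, the standard vortex $V=f(r)e^{i\theta}$. Here $f(0)=0<f'(0)$, $f>0$ for $r>0$, and $1-f=O(r^{-2})$, $f'=O(r^{-3})$ at infinity. For recent results on the stability of steady states we refer to \cite{dPLMWY,Stable}.

The formal theory of moving vortices is due to Neu \cite{Neu}, Pismen and Rodriguez \cite{PR}, and E \cite{E}. Vortices interact like planar charges, and their mobility carries a logarithmic correction. This leads to the length scale $\sqrt{t/\ln t}$, familiar from the coarsening of the XY model \cite{YPKH}. One therefore expects a solution of degree $|d|\ge2$ to break into steady vortices which recede from each other on this scale.

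The rigorous theory mostly concerns the singular limit in which the core size $\varepsilon$ tends to zero. The motion law for simple vortices was established by Lin \cite{Lin}, Jerrard and Soner \cite{JS}, and Sandier and Serfaty \cite{SS}. It was continued through collisions by Serfaty \cite{Se}, and through collisions and splittings by Bethuel, Orlandi and Smets \cite{BOS1,BOS2,BOS3}. These works are the closest to ours. After scaling they bear on time windows $[t,Ct]$ of a solution of \eqref{GL}. However, they allow branchings and a phase drift in every window, they do not select a solution of the limiting system, and they do not describe $u$ on the scale of the cores.

Much less is known about a fixed solution as $t\to\infty$. Annihilation of vortices in degree zero was proved by Bauman, Chen, Phillips and Sternberg \cite{BCPS}. Linearized and symmetric perturbations of a single vortex were studied in \cite{WX,PP}. For $|d|\ge2$, to our knowledge, neither the resolution into vortices nor the rate of separation has been proved. Here even the renormalized energy is unbounded from below, and the total dissipation can be infinite. The usual starting point of bubble decompositions for parabolic flows, as in \cite{JLS}, is thus missing.

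This paper solves the problem for $u_0\in H^1_{loc}$ satisfying
\[
I_d(u_0):=\|u_0\|_\infty+\int_{|x|<1}|\nabla u_0|^2+\int_{|x|>1}\ln^{40}(2+|x|)\Big(|\nabla(e^{-id\theta}u_0)|^2+(1-|u_0|^2)^2\Big)<\infty .
\]
Let $u$ be the unique bounded solution of \eqref{GL}, and put
\[
L(t)=\sqrt{8t/\ln t}.
\]

\begin{theorem}\label{thm1}
Let $d\in\mathbb Z$ and $I_d(u_0)<\infty$. There is an integer $N=N[u_0]$, with $|d|\le N\le d^2$ and $N\equiv d\pmod 2$, such that
\begin{equation}\label{limits}
\int_{\R^2}(1-|u(x,t)|^2)^2dx\to2\pi N,\qquad
\int_t^{2t}\!\!\int_{\R^2}|u_t|^2\to\frac{\pi\ln2}{2}(d^2-N)\qquad\text{as }t\to\infty .
\end{equation}
Every sequence $t_\nu\to\infty$ has a subsequence with the following properties.
\begin{enumerate}
\item[(i)] There are finitely many steady states $U_j$ of degrees $d_j\ne0$, points $x_{j,\nu}$ whose mutual distances tend to infinity, and real functions $\varphi_\nu$ with $\|\nabla\varphi_\nu\|_\infty\to0$, such that
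\[
\Big\|u(\cdot,t_\nu)-e^{i\varphi_\nu}\prod_jU_j(\cdot-x_{j,\nu})\Big\|_{L^\infty(\R^2)}\to0,\qquad \sum_jd_j=d,\qquad\sum_jd_j^2=N .
\]
\item[(ii)] The points $x_{j,\nu}/L(t_\nu)$ converge. Let $a_l$ be their distinct limits, let $S_l$ be the set of $j$ with limit $a_l$, and put $D_l=\sum_{j\in S_l}d_j$. Then $D_l^2=\sum_{j\in S_l}d_j^2$ and
\begin{equation}\label{equil}
D_l\,a_l=\sum_{m\ne l}D_m\frac{a_l-a_m}{|a_l-a_m|^2}\qquad\text{for every }l .
\end{equation}
In particular
\[
\sum_jd_j^2|x_{j,\nu}|^2=\big(4(d^2-N)+o(1)\big)\frac{t_\nu}{\ln t_\nu}.
\]
\end{enumerate}
\end{theorem}

The largest value $N=d^2$ is attained by the radial steady vortex of degree $d$. Our second result concerns the smallest value. By conjugation we may take $d\ge1$.

\begin{theorem}\label{thm2}
Let $d\ge1$.
\begin{enumerate}
\item[(i)] If $b_1,\dots,b_d\in\R^2$ are distinct and $\ell$ is large, then $u_0=\prod_jV(\cdot-\ell b_j)$ has $N[u_0]=d$.
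\item[(ii)] If $I_d(u_0)<\infty$ and $B>0$, there is $\epsilon>0$ such that $N[v_0]\le N[u_0]$ whenever $I_d(v_0)\le B$ and $\|v_0-u_0\|_\infty<\epsilon$. In particular the property $N=d$ is stable.
\item[(iii)] If $N[u_0]=d$, then for large $t$ the solution has exactly $d$ zeros $x_j(t)$, and
\[
u(x,t)=e^{i\varphi(x,t)}\prod_{j=1}^dV(x-x_j(t))+o(1)
\]
uniformly in $x$, with $\varphi$ real and $\|\nabla\varphi(\cdot,t)\|_\infty\to0$. The distance from $(x_j(t)/L(t))_j$ to the critical set of $\frac12\sum_j|a_j|^2-\sum_{j<m}\ln|a_j-a_m|$ tends to zero. For $d=2$,
\[
|x_1(t)-x_2(t)|=(4+o(1))\sqrt{t/\ln t}.
\]
\end{enumerate}
\end{theorem}

\begin{remark}\leavevmode
\begin{itemize}
\item The exponent $40$ is not optimized. We do not treat data with no logarithmic moment.
\item The integer $N$ does not depend on the sequence of times. We do not claim this for the profiles or for the solution of \eqref{equil}; in particular a slow rotation is not excluded.
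\item We do not know whether $N=|d|$ holds for a dense set of data.
\end{itemize}
\end{remark}

A similar logarithm appears in the work of Wei, Zhang and Zhou \cite{WZZ} on $u_t=\Delta u+u^3$ in $\R^4$. There the dilation mode of the bubble just fails to be square integrable. Its tail is handed to the linear heat equation, and testing against the mode gives a non-local equation for the scale. The leading part of that equation is local, with coefficient $\ln t$.

The translation mode of a vortex has the same defect, as the following formal computation shows. A vortex of degree $d_j$ at $x_j(t)$ creates a phase correction with $\varphi_t-\Delta\varphi=d_j\,\dot x_j\cdot \bar x^\perp/|\bar x|^2$, where $\bar x=x-x_j$. Write $\varphi=\bar x^\perp\cdot\psi(|\bar x|,t)$. To leading order, $\psi$ solves the radial heat equation in $\R^4$ with source $d_j\dot x_j|\bar x|^{-2}$, which is the correction problem of \cite{WZZ}. Balancing the phase gradients at the core gives
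\[
\frac{d_j}4\int_{t/2}^{t-1}\frac{\dot x_j(\tau)}{t-\tau}\,d\tau\approx\sum_{m\ne j}d_m\frac{x_j-x_m}{|x_j-x_m|^2}.
\]
Replacing the integral by $\dot x_j\ln t$, and $\dot x_j$ by $x_j/2t$, yields \eqref{equil}.

In our proof we split off an outer phase, control it in Section \ref{sec5} by the heat equation as in \cite{WZZ}, and test against the translation modes, whose Gram matrix supplies the factor $\ln t$. As the solution is arbitrary, the gluing construction of \cite{WZZ} cannot be used. Its place is taken by an almost monotone energy with weight $e^{|x|^2/4t}$. This weight goes back to Escobedo and Kavian \cite{EK}, and related relative entropies appear in the study of expanders \cite{De}. The main new point is that the growth of the weighted energy can be computed up to an integrable error. Hence the dissipation \emph{in self-similar variables} is finite.

We also use, and prove in the form we need, three ideas from the singular limit: the covering argument of Struwe \cite{St}, the additivity of squared degrees across scales \cite{Se,BOS2}, and the computation of forces from the stress tensor \cite{BBH,JS}.

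\medskip\noindent\textbf{Notations.}
\begin{itemize}
\item $s=\ln t$, $q=1-|u|^2$, $p=q^2/4$ and $P(t)=\int_{\R^2}p$.
\item For complex numbers, $a\cdot b=\operatorname{Re}(\bar ab)$ and $a\times b=\operatorname{Im}(\bar ab)$. For $x\in\R^2$, $x^\perp=(-x_2,x_1)$ and $\langle x\rangle=\sqrt{1+|x|^2}$. The polar angle about $z$ is $\theta_z$.
\item $\eta$ is smooth and nonincreasing, equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$, and satisfies $|\eta'|^2\le C\eta$. We put $\eta_{z,r}(x)=\eta(|x-z|/r)$.
\item $\|\cdot\|_m$ is the norm of $L^m(\R^2)$, $B_r=B(0,r)$, and $\Q=\nabla\Delta^{-1}\dv$ is the projection onto gradients.
\item $a\lesssim b$ means $a\le Cb$. Unless stated otherwise, constants depend only on $d$ and on $C_0$ in \eqref{H}. In Sections \ref{sec2}--\ref{sec4}, ``$t$ large'' means that $t\ge t_0$ and that $t$ exceeds such a constant.
\end{itemize}

\section{The far field and the self-similar energy}\label{sec2}

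\subsection{Basic estimates}
For $T\ge1$ put
\[
A^T=d\,\big(1-\eta(2|x|/\sqrt T)\big)\nabla\theta,\qquad
\hat e^{\,T}=\tfrac12|(\nabla-iA^T)u|^2+\tfrac14\big(q-|A^T|^2\big)^2 .
\]
The field $A^T$ is divergence free, equals $d\nabla\theta$ for $|x|\ge\sqrt T$, and satisfies $|A^T|\lesssim(|x|+\sqrt T)^{-1}$. We consider solutions on $[t_0,\infty)$, $t_0\ge3$, such that for all $t,T\ge t_0$
\begin{equation}\label{H}
\|u(\cdot,t)\|_{C^3}\le C_0,\qquad \int\hat e^{\,T}(\cdot,t_0)\le C_0\ln T,\qquad\int_{|x|>\sqrt T}\hat e^{\,T}(\cdot,t_0)\le C_0(\ln T)^{-40}.
\end{equation}

\begin{lemma}\label{far}
If $I_d(u_0)\le B$, then \eqref{H} holds with $t_0=3$ and $C_0=C_0(d,B)$. If \eqref{H} holds, then for $T\ge t_0$ and $0\le\mu\le\sqrt{40\ln\ln T}$,
\[
\sup_{t_0\le t\le T}\int_{|x|\ge\mu\sqrt T}\hat e^{\,T}+\int_{t_0}^T\!\!\int_{|x|\ge\mu\sqrt T}|u_t|^2\lesssim e^{-\mu^2/3}\ln T .
\]
\end{lemma}

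The proof is in Appendix \ref{appA}. From now on we assume \eqref{H}. At time $t$ we write $A$, $\hat e$ for the objects with $T=t$, and $\nabla_A=\nabla-iA$. Since $e\lesssim\hat e+|A|^2$ and $p\lesssim \hat e+|A|^4$, the case $\mu=0$ gives
\begin{equation}\label{logE}
\int\hat e+P\lesssim s,\qquad\int_{B(z,r)}e\lesssim s\quad\text{for all }z\text{ and }r\le2\sqrt t .
\end{equation}

Multiplying the equation by $Y\cdot\nabla u$, where $Y\in C^1_c(\R^2;\R^2)$, gives
\begin{equation}\label{stress}
\int u_t\cdot(Y\cdot\nabla u)=\int\big(e\dv Y-\partial_iY_m\,\partial_iu\cdot\partial_mu\big).
\end{equation}
For $Y=h(r)(x-z)$ with $r=|x-z|$, this is the Pohozaev identity
\begin{equation}\label{poh}
\int h\,u_t\cdot\big((x-z)\cdot\nabla u\big)=2\int hp+\int rh'(r)\big(e-|u_r|^2\big).
\end{equation}
We also record the equation
\begin{equation}\label{qeq}
-\Delta q+2|u|^2q=2|\nabla u|^2+2u\cdot u_t .
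\end{equation}

Fix a smooth $\zeta$ with $\zeta(\tau)=1/\tau$ for $\tau\ge\frac12$, and define
\[
J=u\times\nabla u,\qquad\tilde J=\zeta(|u|^2)J,\qquad g=\Q(J-A).
\]
Where $|u|^2\ge\frac12$, the field $\tilde J$ is the gradient of the phase of $u$. Everywhere $|\tilde J-J|\lesssim|q|$. We have $J-A=u\times\nabla_Au-qA\in L^2$, and $g$ is unchanged if $A$ is replaced by another $A^T$. We call $g$ the \emph{outer field}. Since $\dv g=\dv J=u\times u_t$,
\begin{equation}\label{g}
\|g\|_2\lesssim\sqrt s,\qquad\|\nabla g\|_2\lesssim\|u_t\|_2,\qquad\|g\|_4^4\lesssim s\|u_t\|_2^2 .
\end{equation}

Suppose that $t$ is large, $r\ge\sqrt t$, and $|u|^2\ge\frac12$ on $\{|x|\ge r\}$. As $\tilde J-A\in L^2$, the degree of $u$ on $|x|=r$ is $d$. So $A\cdot(\tilde J-A)$ has mean zero on this circle. Moreover
\[
e-\tfrac12|A|^2=\hat e-\tfrac14|A|^4+(1-q)A\cdot(\tilde J-A),\qquad|qA\cdot(\tilde J-A)|\lesssim|A|(\hat e+|A|^4).
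\]
Therefore
\begin{equation}\label{circle}
-C\oint_{|x|=r}|A|^4\le\oint_{|x|=r}\Big(e-\frac{d^2}{2r^2}\Big)\le C\oint_{|x|=r}\big(\hat e+|A|^4\big).
\end{equation}

\subsection{The weighted energy}
Put
\[
M=\sqrt{40\ln s},\qquad\chi=\eta\Big(\frac{|x|}{\sqrt t}-M+1\Big),\qquad\rho=e^{|x|^2/4t},\qquad Z=u_t+\frac{x\cdot\nabla u}{2t},
\]
\[
\FF(s)=\int\chi\rho\Big(e-\frac{d^2}{2|x|^2}\mathbf 1_{\{|x|>\sqrt t\}}\Big)dx,\qquad\DD(s)=t\int\chi\rho|Z|^2dx .
\]
On the support of $\chi$ we have $\rho\le s^{10+o(1)}$.

\begin{lemma}\label{mono}
For large $t$,
\begin{align}
\FF'(s)&\le-\tfrac12\DD+\int\chi\rho\,p+Cs^{-2},\label{Fprime}\\
t\int\chi|u_t|^2+\frac1{4t}\int\chi|x\cdot\nabla u|^2&=t\int\chi|Z|^2+\pi d^2-2P+O(s^{-2}).\label{pyth}
\end{align}
\end{lemma}

\begin{proof}
Lemma \ref{far} with $\mu=M-1$ and the Lipschitz bound on $u$ show that $|u|^2\ge\frac12$ for $|x|\ge M\sqrt t$. So \eqref{circle} applies in $\Gamma=\{M\le|x|/\sqrt t\le M+1\}$. Lemma \ref{far} with $\mu=M$ gives
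\begin{equation}\label{Gamma}
\sup_\Gamma\rho\cdot\int_{|x|\ge M\sqrt t}(\hat e+|A|^4)\le s^{10+1-40/3+o(1)}\le s^{-2}.
\end{equation}
Let $y=x/\sqrt t$ and $v(y,s)=u(x,t)$. Then $v_s=tZ=\rho^{-1}\dv(\rho\nabla v)+e^sqv$, and $e\,dx=(\frac12|\nabla v|^2+e^sp)\,dy$. Differentiating at fixed $y$,
\[
\FF'=-\DD+\int\chi\rho\,p\,dx-\int\rho\,\partial_{|y|}\chi\;v_{|y|}\cdot v_s\,dy+\int\chi_s\rho\Big(e-\frac{d^2}{2|x|^2}\Big)dx .
\]
The third term is at most $\frac12\DD+C\int_\Gamma\rho|u_r|^2dx$, and $|u_r|^2\le2\hat e$. The function $\chi_s$ is bounded, radial and supported in $\Gamma$. Thus \eqref{circle} and \eqref{Gamma} give \eqref{Fprime}.

For the same reasons, \eqref{poh} with $z=0$ and $h=\chi$ gives $\int\chi u_t\cdot(x\cdot\nabla u)=2P-\pi d^2+O(s^{-2})$. Expanding $|Z|^2$ yields \eqref{pyth}.
\end{proof}

\section{Inner--outer decomposition at a fixed time}\label{sec3}

\subsection{Cores and clusters}
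Let $\delta\in(0,\frac12)$ be the small constant fixed in Section \ref{sec7}, and put
\[
\Omega(t)=\{x:\ |q|+|\nabla u|\ge\delta\}.
\]
Equation \eqref{qeq} and compactness in $C^2$ give the following fact. For each $\epsilon>0$ there is $c>0$ such that
\begin{equation}\label{clear}
\int_{B(z,1)}(p+|u_t|^2)\le c\quad\Longrightarrow\quad|q(z)|+|\nabla u(z)|<\epsilon .
\end{equation}
In particular, if $\|u_t\|_2$ is small, then
\begin{equation}\label{core}
\int_{B(z,1)}p\ge c_0>0\qquad\text{for all }z\in\Omega(t).
\end{equation}

Suppose that $\Omega(t)$ is covered by $k$ unit discs. After merging, it lies in the interior of at most $k$ disjoint closed discs of radius at most $C(k)$, each meeting $\Omega(t)$. In the $i$-th disc choose a point $\xi_i\in\Omega(t)$, called a \emph{core}, and let $\kappa_i$ be the degree of $u$ on the boundary of the disc. Then $|\kappa_i|\le C(k)$. Define
\[
k_i=\frac{(x-\xi_i)^\perp}{\langle x-\xi_i\rangle^2},\qquad K=\sum_i\kappa_ik_i,\qquad\RR=\nabla u-iu(K+g).
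\]
Thus $K$ carries the slowly decaying tails of the translation modes, and $\RR$ is the remainder.

\begin{prop}\label{rem}
In this situation, suppose that $R\ge1$ and $R(\|u_t\|_2^2+\|g\|_4^4)\le1$. Let $\sigma=R^{-1}+\sum_i\langle x-\xi_i\rangle^{-1}$. Then $\sum_i\kappa_i=d$ and
\[
\int\sigma^{-1}\big(q^2+|\RR|^2+|\tilde J-K-g|^2\big)\le C(k).
\]
\end{prop}

The proof is given in Section \ref{sec7}. In the rest of this subsection the hypotheses of Proposition \ref{rem} hold, and constants may depend on $k$. The functions $q$, $\RR$ and $\tilde J-K-g$ are then bounded in $L^2$, and
\begin{equation}\label{tight}
\int_{\{\min_i|x-\xi_i|\ge r\}}\big(q^2+|\RR|^2\big)\lesssim r^{-1}+R^{-1}.
\end{equation}

\begin{lemma}\label{locpoh}
Let $r\ge1$ and $\Lambda\ge10$. Suppose that no core lies in $\{r/\Lambda\le|x-z|\le\Lambda r\}$, and let $D$ be the sum of the degrees of the cores in $B(z,r)$. Then
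\[
2\int\eta_{z,r}\,p-\pi D^2=\int\eta_{z,r}\,u_t\cdot\big((x-z)\cdot\nabla u\big)+O(\epsilon+\epsilon^2),
\]
where $\epsilon=\Lambda^{-1}+r^{-1/2}+R^{-1/2}+\|g\|_{L^2(B(z,2r))}$.
\end{lemma}

\begin{proof}
On the annulus $r\le|x-z|\le2r$, the functions $K-D\nabla\theta_z$, $g$, $\RR$ and $q$ are $O(\epsilon)$ in $L^2$. Hence $e-|u_r|^2$ differs there from $D^2/(2|x-z|^2)$ by $O(\epsilon+\epsilon^2)$ in $L^1$. Insert this in \eqref{poh}.
\end{proof}

We call $r$ a \emph{$\Lambda$-gap} if no distance $|\xi_i-\xi_j|$ lies in $[r/\Lambda,\Lambda r]$. In that case $|\xi_i-\xi_j|<r$ is an equivalence relation, and its classes are the \emph{$r$-clusters}. For a cluster $\CC$, let $z_\CC$ be one of its cores and let $D_\CC$ be its total degree.

\subsection{Good times}
A large time $t$ is \emph{good} if $\|u_t\|_2\le t^{-1/4}$. By Lemma \ref{far}, the large times in $[T/2,T]$ that are not good have measure $O(\sqrt T\ln T)$.

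\begin{lemma}\label{good}
There are constants $C_1\ge1$ and $\gamma>0$ such that the following holds at every good time.
\begin{enumerate}
\item[(a)] Each $z\in\Omega(t)$ satisfies $\int_{B(z,t^{1/10})}e\gtrsim s$ and $|z|\lesssim\sqrt t$.
\item[(b)] Proposition \ref{rem} applies with $k\lesssim1$ and $R=t^{1/3}$.
\item[(c)] $\FF\ge-C$ and $\int\chi\rho\,p\le C_1$.
\item[(d)] There is a $t^\gamma$-gap $r_*\in[t^{1/10},t^{1/5}]$. Each $r_*$-cluster has $D_\CC\ne0$ and
\[
\int\eta_{z_\CC,r_*}\,p=\frac\pi2D_\CC^2+O(t^{-\gamma}).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For $r\le t^{1/5}$ and $h=\eta_{z,r}$, the left side of \eqref{poh} is $O(t^{-1/20}\sqrt s)$ by \eqref{logE}. So $\int_{B(z,r)}p\lesssim\int_{r<|x-z|<2r}e+t^{-1/20}\sqrt s$. Averaging over dyadic $r$ gives, for fixed $0<a<b\le\frac15$,
\[
\int_{B(z,t^a)}p\lesssim\frac1s\int_{B(z,t^b)}e+t^{-1/20}\sqrt s .
\]
Take $(a,b)=(\frac1{20},\frac1{10})$. With \eqref{core} we get the lower bound in (a). The same bound holds for $\hat e$, because $|A|^2\lesssim1/t$. Lemma \ref{far}, with $\mu$ a large constant, then gives $|z|\lesssim\sqrt t$. By \eqref{logE}, $\Omega(t)$ is covered by boundedly many discs of radius $2t^{1/10}$.

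Now take $(a,b)=(\frac3{20},\frac15)$. It follows that $\int p\lesssim1$ on the concentric discs of radius $t^{3/20}$. By \eqref{core}, $\Omega(t)$ is covered by boundedly many unit discs. Together with \eqref{g} this proves (b).

Choose a constant $\mu\ge2$ with $\Omega(t)\subset B_{\mu\sqrt t/2}$. In $B_{\mu\sqrt t}$ the weight $\rho$ is bounded, and $P\lesssim1$. Outside this disc we use \eqref{circle} for $\FF$ and \eqref{tight} for $p$. This proves (c).

There are boundedly many distances between cores, so a gap as in (d) exists for a small constant $\gamma\le\frac1{50}$. By \eqref{g}, $\|g\|_{L^2(B(z,2r_*))}\lesssim r_*^{1/2}\|g\|_4\lesssim t^{-1/40}s^{1/4}$. Lemma \ref{locpoh} gives the formula in (d), and \eqref{core} gives $D_\CC\ne0$.
\end{proof}

At a good time, $\sum^*$ denotes a sum over the $r_*$-clusters, and we put
\[
N(t)={\sum}^*D_\CC^2 .
\]
This is a bounded integer, and $P(t)=\frac\pi2N(t)+O(t^{-\gamma})$ by \eqref{tight}.

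\section{Orthogonal equations for the positions of the vortices}\label{sec4}

A good time is \emph{quiet} if $\DD\le4C_1$. At a quiet time, \eqref{pyth} gives
\begin{equation}\label{quiet}
\int\chi|u_t|^2\lesssim\frac1t,\qquad\int\chi|x\cdot\nabla u|^2\lesssim t .
\end{equation}

\subsection{The logarithmic factor}

\begin{lemma}\label{conf}
At a quiet time all cores satisfy $|\xi_i|\lesssim L$. For each fixed $\mu\ge1$ and large quiet $t$,
\[
\|g\|_{L^4(B_{\mu\sqrt t})}\le C(\mu)\,t^{-1/4}.
\]
\end{lemma}

\begin{proof}
Let $z=z_\CC$ for an $r_*$-cluster, and consider the annulus $r_*t^{-\gamma/2}\le|x-z|\le r_*$. There $\chi=1$, $|u|^2\ge\frac12$, and $\nabla u-iuD_\CC\nabla\theta_z$ is $o(1)$ in $L^2$. Since $x\cdot\nabla\theta_z=z\cdot\nabla\theta_z$ and $D_\CC\neq0$, the $L^2$ norm of $x\cdot\nabla u$ on the annulus is at least $c|z|\sqrt s-o(|z|+r_*)$. By \eqref{quiet}, $|z|\lesssim L$.

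Let $B=B_{2\mu\sqrt t}$. Since $x\cdot k_i=\xi_i\cdot k_i$, we have $\|x\cdot K\|_{L^2(B)}\le C(\mu)L\sqrt s\le C(\mu)\sqrt t$. Also $|x\cdot\tilde J|\lesssim|x\cdot\nabla u|$ and $\|\tilde J-K-g\|_2\lesssim1$. Hence $\|x\cdot g\|_{L^2(B)}\le C(\mu)\sqrt t$.

Write $g=\nabla\Phi+\nabla H$ in $B$, where $\Delta\Phi=u\times u_t$, $\Phi=0$ on $\partial B$, and $H$ is harmonic. By \eqref{quiet} and scaling, $\|\nabla\Phi\|_{L^2(B)}+t^{1/4}\|\nabla\Phi\|_{L^4(B)}\le C(\mu)$. The radial and tangential derivatives of $H$ have equal $L^2$ norms on each circle about the origin. Thus
\[
\int_B|x|^2|\nabla H|^2=2\int_B|x\cdot\nabla H|^2\le C(\mu)t .
\]
Interior estimates and the maximum principle give $|\nabla H|\le C(\mu)t^{-1/2}$ in $B_{\mu\sqrt t}$.
\end{proof}

If $r\ge1$ and $\xi_i,\xi_j\in B(z,r/2)$, then
\begin{equation}\label{gram}
\int\eta_{z,r}\,k_i\otimes k_j=\pi\ln\frac r{\langle\xi_i-\xi_j\rangle}\,\mathrm{Id}+O(1).
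\end{equation}
Indeed, the region $|x-\xi_i|\le2\langle\xi_i-\xi_j\rangle$ contributes $O(1)$, and outside it $k_j=k_i+O(\langle\xi_i-\xi_j\rangle|x-\xi_i|^{-2})$. The same formula holds with $\mathbf 1_{B(z,r)}$ in place of $\eta_{z,r}$. The next lemma sums these logarithms.

\begin{lemma}\label{logsum}
There is a constant $\Lambda\ge10$ with the following properties at every large quiet time. Call $r$ \emph{admissible} if it is a $\Lambda$-gap and $\Lambda^2\le r\le L/\Lambda$.
\begin{enumerate}
\item[(a)] If $r<r'$ are admissible, each $r'$-cluster $\CC'$ satisfies $D_{\CC'}^2=\sum D_\CC^2$, the sum being over the $r$-clusters contained in $\CC'$.
\item[(b)] For each locally Lipschitz $F:\R^2\times\R^2\to\R$,
\[
\sum_{i,j}\kappa_i\kappa_jF\Big(\frac{\xi_i}L,\frac{\xi_j}L\Big)\ln\frac L{\langle\xi_i-\xi_j\rangle}=\ln L\;{\sum}^*D_\CC^2F\Big(\frac{z_\CC}L,\frac{z_\CC}L\Big)+O_F(1).
\]
\end{enumerate}
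\end{lemma}

\begin{proof}
Apply Lemma \ref{locpoh} to a cluster at an admissible radius $r$. By \eqref{quiet} and \eqref{logE}, the term containing $u_t$ is $O(r\sqrt{s/t})=O(1/\Lambda)$. By Lemma \ref{conf}, the term containing $g$ is $O(s^{-1/4})$. So
\[
2\int\eta_{z_\CC,r}\,p=\pi D_\CC^2+O(1/\Lambda)+o(1).
\]
The function $\eta_{z_{\CC'},r'}-\sum_{\CC\subset\CC'}\eta_{z_\CC,r}$ vanishes within distance $r/2$ of every core. By \eqref{tight}, the two integers in (a) differ by $O(1/\Lambda)+o(1)$. They are therefore equal if $\Lambda$ is large. We fix such a $\Lambda$.

For (b), note that $\ln\frac L{\langle\xi_i-\xi_j\rangle}=\int_1^L\mathbf 1_{\{|\xi_i-\xi_j|<r\}}\frac{dr}r+O(1)$. The radii in $[1,L]$ that are not admissible have bounded $dr/r$ measure. The radius $r_*$ is admissible, so by (a), for every admissible $r$,
\[
\sum_{|\xi_i-\xi_j|<r}\kappa_i\kappa_jF\Big(\frac{\xi_i}L,\frac{\xi_j}L\Big)={\sum}^*D_\CC^2F\Big(\frac{z_\CC}L,\frac{z_\CC}L\Big)+O_F\Big(\frac{r+r_*}L\Big).
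\]
Integrating in $r$ proves (b).
\end{proof}

\subsection{Testing against translations}

\begin{prop}\label{force}
Let $t_\nu\to\infty$ be quiet times with $\DD\to0$. After passing to a subsequence, assume that the number of cores and their degrees are constant, and that the points $\xi_i/L$ converge. Let $a_l$ be the distinct limits, and let $D_l$ be the total degree of the cores with limit $a_l$. Then \eqref{equil} holds, and for large $\nu$, $D_l^2$ is the sum of $D_\CC^2$ over the $r_*$-clusters with limit $a_l$.
\end{prop}

\begin{proof}
For small fixed $\epsilon$, the radius $\epsilon L$ is admissible when $\nu$ is large. So the last assertion follows from Lemma \ref{logsum}(a). In particular $D_l\ne0$.

Fix $l$ and a unit vector $\mathbf e$. Let $h=\eta_{La_l,\epsilon L}$, and multiply \eqref{stress}, with $Y=h\mathbf e$, by $L$. On the left write $u_t=Z-x\cdot\nabla u/2t$. The term with $Z$ is $O(L\sqrt{\DD/t}\sqrt s)=o(1)$. On the support of $h$ we have $|x|\lesssim L$, while $\nabla u-iuK$ and $q$ are $O(1)$ in $L^2$. The cores whose limit is not $a_l$ contribute $O(1)$ to $K$ in $L^2$ there. Using $x\cdot k_i=\xi_i\cdot k_i$, \eqref{gram} and Lemma \ref{logsum}(b), we find
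\[
\int h\,(x\cdot\nabla u)\cdot(\mathbf e\cdot\nabla u)=\int h\,(x\cdot K)(\mathbf e\cdot K)+O(L\sqrt s)=\pi L\ln L\,\big(D_l^2\,a_l\cdot\mathbf e+o(1)\big).
\]
Since $L^2\ln L/2t\to2$, the left side tends to $-2\pi D_l^2\,a_l\cdot\mathbf e$.

On the support of $\nabla h$, both $\nabla u-iuK$ and $q$ are $o(1)$ in $L^2$, by \eqref{tight} and Lemma \ref{conf}. Moreover $LK(L\,\cdot)\to K_\infty=\sum_mD_m\nabla\theta_{a_m}$ away from the $a_m$. The tensor $S=K_\infty\otimes K_\infty-\frac12|K_\infty|^2\mathrm{Id}$ is divergence free away from these points. So the right side tends to $\oint S\mathbf n\cdot\mathbf e$, taken over any small circle about $a_l$ with outer normal $\mathbf n$. Let $c=\sum_{m\ne l}D_m\nabla\theta_{a_m}(a_l)$. Shrinking the circle, we see that this integral equals
\[
D_l\int_0^{2\pi}\big((c\cdot\mathbf n)\mathbf n^\perp-(c\cdot\mathbf n^\perp)\mathbf n\big)\cdot\mathbf e\,d\theta=2\pi D_l\,c^\perp\cdot\mathbf e=-2\pi D_l\sum_{m\ne l}D_m\frac{a_l-a_m}{|a_l-a_m|^2}\cdot\mathbf e .
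\]
Dividing by $-2\pi D_l$ gives \eqref{equil}.
\end{proof}

\subsection{Finite dissipation in self-similar variables}
For integers $n\ge0$ put
\[
\GG_n(s)=\FF(s)-\frac\pi2\big(ns+(d^2-n)\ln s\big).
\]

\begin{prop}\label{static}
At a large quiet time, with $n=N(t)$,
\[
-C\le\GG_n\le\frac s2,\qquad\GG_n'\le-\frac14\DD+Cs^{-9/8}.
\]
\end{prop}

\begin{proof}
\emph{Step 1. The size of $\FF$.} In $B_{\sqrt t}$ write $\nabla u=iuK+iug+\RR$. By Lemma \ref{conf} and Proposition \ref{rem}, the following integrals over $B_{\sqrt t}$ are bounded:
\[
\int|K||g|\le\|K\|_{L^{4/3}}\|g\|_{L^4},\qquad\int|K||\RR|\lesssim\Big(\int\sigma|K|^2\Big)^{1/2},\qquad\int\big(|q||K|^2+|g|^2+|\RR|^2+p\big).
\]
By \eqref{gram} and Lemma \ref{logsum}(b) with $F=1$,
\[
\int_{B_{\sqrt t}}e=\frac12\int_{B_{\sqrt t}}|K|^2+O(1)=\pi n\ln L+\pi d^2\ln\frac{\sqrt t}L+O(1)=\frac\pi2\big(ns+(d^2-n)\ln s\big)+O(1).
\]
Inserting the weight changes this by at most $Ct^{-1}\int_{B_{\sqrt t}}|x|^2e\lesssim1+L^2s/t\lesssim1$.

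For a fixed integer $\mu\ge2$, the region $1\le|x|/\sqrt t\le\mu$ contributes $O_\mu(1)$ to $\FF$. By \eqref{circle}, Lemma \ref{far} and \eqref{Gamma}, the contribution of $|x|\ge\mu\sqrt t$ lies between $-o(1)$ and
\[
Cs\sum_{m\ge\mu}e^{(m+1)^2/4-m^2/3}+o(1).
\]
This is at most $s/4$ if $\mu$ is a large constant. The bounds on $\GG_n$ follow.

\emph{Step 2. The second moment.} Let $r=\sqrt t\,s^{-1/4}$ and $h=\eta_{0,r}$. By Lemma \ref{conf}, Lemma \ref{locpoh} applies with $z=0$, $D=d$, a gap ratio comparable to $s^{1/4}$, and $\|g\|_{L^2(B_{2r})}\lesssim s^{-1/8}$. Substituting $u_t=Z-x\cdot\nabla u/2t$ and using \eqref{quiet}, we get
\[
\frac1{2t}\int h|x\cdot\nabla u|^2=\pi(d^2-n)+O\big(s^{-1/8}+\sqrt\DD\big).
\]
On the other hand, $\|x\cdot\nabla u-iu\,x\cdot K\|_{L^2(B_{2r})}\lesssim r$ and $\int|q||x\cdot K|^2\lesssim L^2$. Hence \eqref{gram} and Lemma \ref{logsum}(b), with $F(a,b)=a\cdot b$, give
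\[
\int h|x\cdot\nabla u|^2=\int h\Big|\sum_i\kappa_i\,\xi_i\cdot k_i\Big|^2+O(ts^{-1/4})=\frac{\pi s}2\,{\sum}^*D_\CC^2|z_\CC|^2+O(ts^{-1/4}).
\]
Comparing the two formulas,
\begin{equation}\label{virial}
{\sum}^*D_\CC^2\frac{|z_\CC|^2}{4t}=\frac{d^2-n}s+O\Big(s^{-9/8}+\frac{\sqrt\DD}s\Big).
\end{equation}

\emph{Step 3. The growth of $\FF$.} By Lemma \ref{good}(d) and \eqref{tight},
\[
\int\chi\rho\,p=\frac\pi2{\sum}^*D_\CC^2\rho(z_\CC)+O(t^{-\gamma}).
\]
Here $\rho(z_\CC)=1+|z_\CC|^2/4t+O(s^{-2})$. So \eqref{virial} and Young's inequality give
\[
\int\chi\rho\,p\le\frac\pi2\Big(n+\frac{d^2-n}s\Big)+\frac14\DD+Cs^{-9/8}.
\]
Insert this in \eqref{Fprime}.
\end{proof}

\begin{prop}\label{finite}
\leavevmode
\begin{enumerate}
\item[(a)] There is $s_*=s_*(d,C_0)$ with the following property. If $\GG_n(s_1)\le s_1/2$ for some $n\ge0$ and some $s_1\ge\max\{s_*,\ln t_0\}$, then $N(t)\le n$ at all later quiet times, and
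\[
\GG_n(s)+\frac14\int_{s_1}^s\DD\le\GG_n(s_1)+1\qquad\text{for all }s\ge s_1 .
\]
\item[(b)] There are arbitrarily large quiet times, and $N(t)$ equals a fixed integer $N$ at all sufficiently late ones. Moreover $\GG_N$ is bounded from above and $\int^\infty\DD\,ds<\infty$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\beta(s)=Cs^{-9/8}+s^{12}\mathbf 1_{\{t\text{ is not good}\}}$. By the bound on the measure of the times that are not good, $\int_{s_1}^\infty\beta\le1$ when $s_*$ is large. We claim that
\begin{equation}\label{Gprime}
\GG_n'\le-\tfrac14\DD+\beta\qquad\text{unless $t$ is quiet and }N(t)>n .
\end{equation}
Note that $\GG_n'\le\FF'$, and that $\GG_n'$ decreases with $n$. If $t$ is not good, use \eqref{Fprime} and $\int\chi\rho\,p\le s^{11+o(1)}$. If $t$ is good but not quiet, use \eqref{Fprime} and $\int\chi\rho\,p\le C_1\le\DD/4$. If $t$ is quiet and $N(t)\le n$, use Proposition \ref{static}. This proves \eqref{Gprime}.

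At a quiet time with $N(t)>n$, Proposition \ref{static} gives $\GG_n\ge\frac\pi2(s-\ln s)-C>s$. So \eqref{Gprime} holds as long as $\GG_n\le s$. Integrating it from $s_1$ gives $\GG_n\le s_1/2+1<s$, and (a) follows by continuity.

Suppose there were no quiet times beyond some point. Then $\DD>4C_1$ outside a set of $s$ of finite measure, and \eqref{Gprime} with $n=0$ would give $\FF\le-s+o(s)$. This contradicts Lemma \ref{good}(c).

Let $N$ be the lower limit of $N(t)$ along quiet times, and choose a late quiet time $t_1$ with $N(t_1)=N$. By Proposition \ref{static}, part (a) applies with $n=N$ and $s_1=\ln t_1$. Thus $N(t)=N$ at all late quiet times. At those times $\GG_N\ge-C$, so the inequality in (a) bounds $\int^\infty\DD$.
\end{proof}

\section{The outer problem: proof of Theorem \ref{thm1}}\label{sec5}

It remains to pass from quiet times to all times. Constants may now depend on the solution.

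By Proposition \ref{finite}, the values of $s$ that are not quiet form a set of finite measure. By \eqref{pyth}, $t\int\chi|u_t|^2\le\DD+C$. By Lemma \ref{far}, $\int_{T/2}^T\int(1-\chi)|u_t|^2\to0$. Hence
\begin{equation}\label{diss}
\int_{T/2}^T\|u_t\|_2^2\,dt\le C,\qquad\int_{T-1}^T\|u_t\|_2^2\,dt\to0\quad\text{as }T\to\infty .
\end{equation}
The linear equation satisfied by $u_t$ gives $\frac d{dt}\|u_t\|_2^2\le2\|u_t\|_2^2$, as well as $u_t\in L^\infty_{loc}H^1$ for large $t$. Therefore
\begin{equation}\label{ut0}
\|u_t(\cdot,t)\|_2\to0\qquad\text{as }t\to\infty .
\end{equation}

\subsection{Controlling the outer field by the heat equation}

\begin{lemma}\label{duh}
Let $t_\nu'\to\infty$ be good times, let $t_\nu'\le t_\nu\le2t_\nu'$, and assume $P\le C$ on $[t_\nu',t_\nu]$. Then $\|g(t_\nu)\|_4\to0$.
\end{lemma}

\begin{proof}
Put $J_0=u\times u_t$, $\tilde J_0=\zeta(|u|^2)J_0$ and $\tilde g=g+\Q(\tilde J-J)$. A direct computation gives
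\[
W:=\partial_t\tilde J-\nabla\tilde J_0=2\big(\zeta(|u|^2)+|u|^2\zeta'(|u|^2)\big)\,u_t\times\nabla u .
\]
This field is supported in $\{|u|^2\le\frac12\}$, a set of bounded area. Since $\dv J=J_0$,
\[
\tilde g_t-\Delta\tilde g=\Q W+\nabla(\tilde J_0-J_0)-\nabla\dv(\tilde J-J).
\]
On $[t_\nu',t_\nu]$ we have $\|W\|_1+\|\tilde J_0-J_0\|_2\lesssim\|u_t\|_2$ and $\|\tilde J-J\|_2\lesssim1$. The operator $\Q$ is bounded on $L^4$ and commutes with the heat semigroup. Fix $\lambda\ge1$. Duhamel's formula, the Cauchy--Schwarz inequality and \eqref{diss} give
\begin{align*}
\|e^{\lambda\Delta}g(t_\nu)\|_4&\lesssim\|g(t_\nu')\|_4+\lambda^{-1/4}+\int_{t_\nu'}^{t_\nu}\Big(\frac{\|u_t(\tau)\|_2}{(t_\nu-\tau+\lambda)^{3/4}}+\frac1{(t_\nu-\tau+\lambda)^{5/4}}\Big)d\tau\\
&\lesssim\|g(t_\nu')\|_4+\lambda^{-1/4}.
\end{align*}
Here $\|g(t_\nu')\|_4\to0$ by \eqref{g}. Also
\[
\|g-e^{\lambda\Delta}g\|_4\lesssim\lambda^{1/4}\|\nabla g\|_2\lesssim\lambda^{1/4}\|u_t\|_2,
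\]
which tends to zero at $t_\nu$ by \eqref{ut0}. Let $\nu\to\infty$ and then $\lambda\to\infty$.
\end{proof}

\subsection{Profiles at all times}
Let $t_\nu$ be as in Lemma \ref{duh}. By \eqref{core}, $\Omega(t_\nu)$ is covered by boundedly many unit discs. By \eqref{ut0} and Lemma \ref{duh}, Proposition \ref{rem} applies with some $R=R_\nu\to\infty$.

Pass to a subsequence along which each distance between cores is bounded or tends to infinity. Choose one core $x_{j,\nu}$ from each group of cores at bounded distance. Along a further subsequence, $u(x_{j,\nu}+\cdot,t_\nu)\to U_j$ in $C^2_{loc}$, where $U_j$ is a steady state. By \eqref{core} and \eqref{BMR}, its degree $d_j$ is not zero. By \eqref{tight} and \eqref{BMR},
\begin{equation}\label{prof}
\lim_{r\to\infty}\limsup_{\nu\to\infty}\int_{\R^2\setminus\bigcup_jB(x_{j,\nu},r)}p=0,\qquad\lim_{r\to\infty}\lim_{\nu\to\infty}\int_{B(x_{j,\nu},r)}p=\frac\pi2d_j^2 .
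\end{equation}
In particular the distance from $P(t_\nu)$ to $\frac\pi2\mathbb Z$ tends to zero.

We claim that $P(t)\to\frac\pi2N$. Otherwise there are $\epsilon\in(0,1)$ and $\bar t_\nu\to\infty$ with $|P(\bar t_\nu)-\frac\pi2N|\ge\epsilon$. Choose quiet times $t_\nu'\in[\bar t_\nu/2,\bar t_\nu]$, so that $P(t_\nu')\to\frac\pi2N$. The function $P$ is continuous. Let $t_\nu$ be the first time after $t_\nu'$ at which $|P-\frac\pi2N|=\epsilon$. Lemma \ref{duh} applies to $t_\nu$, and the previous paragraph gives a contradiction.

Thus $P$ is bounded, and \eqref{prof} holds along a subsequence of \emph{every} sequence $t_\nu\to\infty$. We have $\sum_jd_j^2=N$. We also have $\sum_jd_j=d$, because $\sum_i\kappa_i=d$.

To construct $\varphi_\nu$, put $\Pi_\nu=\prod_jU_j(\cdot-x_{j,\nu})$. Let $r_\nu\to\infty$ so slowly that $r_\nu$ is negligible compared with the distances between the $x_{j,\nu}$, and that the convergence to $U_j$ is uniform on $B_{2r_\nu}$. Outside $\bigcup_jB(x_{j,\nu},r_\nu)$, we have $|q|+|\nabla u|\to0$ uniformly, by \eqref{prof} and \eqref{clear}. The same holds for $\Pi_\nu$. There the quotient $u/\Pi_\nu$ has degree zero around each disc, so it equals $(1+o(1))e^{i\phi_\nu}$ with $\nabla\phi_\nu=o(1)$.

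In $B(x_{j,\nu},2r_\nu)$, the product of the factors of $\Pi_\nu$ other than the $j$-th is $(1+o(1))e^{-i\psi_{j,\nu}}$, with $\nabla\psi_{j,\nu}=o(1)$. After adding a multiple of $2\pi$ to $\psi_{j,\nu}$, we have $\phi_\nu-\psi_{j,\nu}=o(1)$ on the annulus where both are defined. Interpolating with the cut-offs $\eta_{x_{j,\nu},r_\nu}$ gives $\varphi_\nu$. This proves (i).

\subsection{Positions at all times}
Let $t_\nu\to\infty$. Since $\int^\infty\DD<\infty$, there are quiet times $t_\nu'\le t_\nu$ with $t_\nu'/t_\nu\to1$ and $\DD\to0$. Let $a_l$ and $D_l$ be given by Proposition \ref{force} for a subsequence of $t_\nu'$, and write $L=L(t_\nu')$. We claim that, uniformly for $t\in[t_\nu',t_\nu]$,
\begin{equation}\label{stay}
\Omega(t)\subset\bigcup_lB\big(La_l,o(L)\big).
\end{equation}

First let $t$ be good. Fix $\epsilon>0$, and suppose that $z\in\Omega(t)$ has distance at least $4\epsilon L$ from every $La_l$. By Lemma \ref{good}(a), $|z|\lesssim\sqrt t$. Put $h=\eta_{z,\epsilon L}$. At time $t_\nu'$ we have $\int he\le C(\epsilon)$, by Proposition \ref{rem} and Lemma \ref{conf}. Moreover
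\[
\frac d{dt}\int he=-\int h|u_t|^2-\int u_t\cdot(\nabla h\cdot\nabla u)\le\frac{C\sqrt s}{\epsilon L}\|u_t\|_2 .
\]
By \eqref{diss} and $t_\nu-t_\nu'=o(t_\nu)$, we get $\int he=o(s)$ at time $t$. This contradicts Lemma \ref{good}(a).

For the other times we bound the speed of the cores. There is $r_1$ such that, for large $t$, every point of $\Omega(t)$ is within $r_1$ of a zero of $u(\cdot,t)$. Otherwise a sequence of translates would converge to a steady state of nonzero degree, and this forces zeros at bounded distance.

Next, $\|u(t_2)-u(t_1)\|_\infty\lesssim\|u(t_2)-u(t_1)\|_2^{1/2}$ by the Lipschitz bound. So if $\int_{t_1}^{t_2}\|u_t\|_2$ is below a small constant, the zeros of $u(t_2)$ lie in $\Omega(t_1)$. Subdividing an arbitrary interval $[t_1,t_2]$, we see that $\Omega(t_2)$ lies within distance
\[
C\Big(1+\int_{t_1}^{t_2}\|u_t\|_2\Big)
\]
of $\Omega(t_1)$. By \eqref{diss}, each $t_2\in[t_\nu',t_\nu]$ is preceded by a good time $t_1\ge t_\nu'$ with $t_2-t_1\lesssim\sqrt{t_\nu}$. The distance above is then $O(t_\nu^{1/4})=o(L)$. This proves \eqref{stay}.

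Fix a small $\epsilon$. By \eqref{stay}, the degree of $u$ on $\partial B(La_l,\epsilon L)$ equals $D_l$ throughout $[t_\nu',t_\nu]$. The function $t\mapsto\int_{B(La_l,\epsilon L)}p$ is continuous. By \eqref{stay}, and by \eqref{prof} applied to arbitrary times in these intervals, it stays within $o(1)$ of $\frac\pi2\mathbb Z$. At $t_\nu'$ it equals $\frac\pi2D_l^2+o(1)$, by Lemma \ref{good}(d) and Proposition \ref{force}. So it has the same value, up to $o(1)$, at $t_\nu$.

It follows that each $x_{j,\nu}/L$ converges, along a subsequence, to some $a_l$, and that
\[
\sum_{j\in S_l}d_j=D_l,\qquad\sum_{j\in S_l}d_j^2=D_l^2 .
\]
Taking the scalar product of \eqref{equil} with $D_la_l$ and summing gives $\sum_lD_l^2|a_l|^2=\frac12(d^2-N)$. This proves (ii), and also $N\le d^2$. The relations $N\ge|d|$ and $N\equiv d\pmod2$ follow from (i).

Finally, let $\alpha_1^2$ and $\alpha_2^2$ be the two terms on the left of \eqref{pyth}. Then
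\[
|\alpha_1-\alpha_2|^2\le\DD,\qquad\alpha_1^2+\alpha_2^2=\pi(d^2-N)+O(\DD)+o(1).
\]
So $\alpha_1^2=\frac\pi2(d^2-N)+O(\DD+\sqrt\DD)+o(1)$. Integrating over an interval of length $\ln2$ in $s$ gives the second limit in \eqref{limits}. \qed

\section{Stability of the splitting: proof of Theorem \ref{thm2}}

(i) Let $\epsilon=1/(8d^2)$, and define $t_0$ by $\ell=t_0^{1/2-\epsilon}$. By \eqref{limits}, $N$ is unchanged by a shift in time, so we may start the flow at $t_0$. The derivatives of $u_0$ are bounded uniformly in $\ell$, and hence so are those of $u$.

The asymptotics of $V$ give, with constants depending on the $b_j$,
\[
\int_{B_r}e\le\pi d\ln\ell+\pi d^2\ln\frac r\ell+C\quad(r\ge C\ell),\qquad\hat e^{\,T}\le\frac{C\ell^2}{|x|^4}\quad(|x|\ge\sqrt T,\ T\ge t_0).
\]
Since $\ell^2/T\le T^{-2\epsilon}$, condition \eqref{H} holds with $C_0$ independent of $\ell$.

Put $s_0=\ln t_0$. In $B_{\sqrt{t_0}}$ the weight contributes $O(1)$ to $\FF(s_0)$. By \eqref{circle}, the exterior contributes $o(1)$. Thus for large $\ell$,
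\[
\GG_d(s_0)\le\pi d^2\epsilon s_0+C\le\frac{s_0}2 .
\]
Proposition \ref{finite}(a) gives $N\le d$, and hence $N=d$.

\smallskip
(ii) By Lemma \ref{far}, the solutions with data $u_0$ and $v_0$ satisfy \eqref{H} with $t_0=3$ and a common $C_0$. Let $N=N[u_0]$. By Proposition \ref{finite}(b), there is $s_1\ge s_*$ with $\GG_N(s_1)\le s_1/4$ for the solution $u$.

At the fixed time $e^{s_1}$, the solution depends continuously in $C^1$ on its initial value in $L^\infty$. Also $\chi$ has compact support. So $\GG_N(s_1)\le s_1/2$ for the solution with datum $v_0$, if $\epsilon$ is small. Proposition \ref{finite}(a) gives $N[v_0]\le N$.

\smallskip
(iii) If $\sum d_j^2=\sum d_j=d$, then every $d_j$ equals $1$. In the same way every $D_l$ equals $1$, so each $S_l$ has one element. By Mironescu's theorem, each $U_j$ is a translate of $V$ times a constant phase.

The vortex $V$ has a single zero, which is nondegenerate, and the convergence to $U_j$ holds in $C^2_{loc}$. Hence $u(\cdot,t_\nu)$ has exactly $d$ zeros. We may take them as the points $x_{j,\nu}$ and absorb the constant phases into $\varphi_\nu$. Equation \eqref{equil} is then the equation for the critical points in the statement.

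Since every sequence of times has such a subsequence, the assertions hold as $t\to\infty$. For $d=2$, \eqref{equil} gives $a_2=-a_1$ and $|a_1|^2=\frac12$. Therefore $|x_1-x_2|=(\sqrt2+o(1))L$. \qed

\section{Weighted estimate for the remainder: proof of Proposition \ref{rem}}\label{sec7}

In this section $C$ is independent of $k$, $\delta$ and $R$, while $C_k$ may depend on $k$. Put $w=1/\sigma$, so that $w\le R$ and $|\nabla w|\le w/2$. On $\Omega=\Omega(t)$ we have $w\le C_k$, and $|\Omega|\le C_k$.

The function $\langle x\rangle^{-1}$ is a Muckenhoupt $A_1$ weight in the plane. A sum of translates of it and of a constant is an $A_1$ weight with the same bound. So $w$ is an $A_2$ weight with an absolute bound. Calder\'on--Zygmund operators are bounded on $L^2(w\,dx)$ for $A_2$ weights, with norm controlled by the $A_2$ bound \cite{CF}. Hence $b=\Q(\tilde J-J)$ satisfies
\begin{equation}\label{CZ}
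\int w|b|^2\le C\int wq^2 .
\end{equation}

The function $\curl\tilde J$ is bounded and supported in $\Omega$, and its integral over the $i$-th disc is $2\pi\kappa_i$. Put $K_0=\frac{x^\perp}{2\pi|x|^2}*\curl\tilde J$. The divergence free part of $\tilde J-A\in L^2$ has the same curl as $K_0-A$. Their difference is harmonic, and it is the sum of an $L^2$ field and a field tending to zero at infinity. So it vanishes. Thus $K_0-A\in L^2$, which forces $\sum\kappa_i=d$, and
\begin{equation}\label{hodge}
\tilde J=K_0+g+b .
\end{equation}
Moreover $|K_0|\le C_k\sum_i\langle x-\xi_i\rangle^{-1}$ and $|K_0-K|\le C_k\sum_i\langle x-\xi_i\rangle^{-2}$. Since $w\le\langle x-\xi_i\rangle$ for each $i$,
\begin{equation}\label{K0}
\int w\big(|K_0|^4+|K_0-K|^2\big)\le C_k .
\end{equation}

Let $X=\int w(q^2+|\nabla q|^2)$. This is finite, because $w$ is bounded and $|\nabla q|\le C|\nabla_Au|$. Multiply \eqref{qeq} by $wq$ and integrate. Using $|u|^2\ge\frac12$ outside $\Omega$, we obtain
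\[
X\le C_k+CR\|u_t\|_2^2+C\int_{\Omega^c}w|\nabla u|^4 .
\]
Outside $\Omega$ we have $|\nabla u-iu\tilde J|\le C|\nabla q|$. So, by \eqref{hodge},
\[
|\nabla u|\le C(|\nabla q|+|b|)+C(|K_0|+|g|).
\]
Also $|\nabla u|\le\delta$ there. Distinguishing which of the two brackets is larger, we get
\[
|\nabla u|^4\le C\delta^2\big(|\nabla q|^2+|b|^2\big)+C\big(|K_0|^4+|g|^4\big)\qquad\text{in }\Omega^c .
\]
With \eqref{CZ} and \eqref{K0}, this gives
\[
X\le C_k+CR\big(\|u_t\|_2^2+\|g\|_4^4\big)+C\delta^2X .
\]
We now fix $\delta$ with $C\delta^2\le\frac12$. This choice does not depend on $k$, and it gives $X\le C_k$. Finally,
\[
\tilde J-K-g=(K_0-K)+b,\qquad\RR=(\nabla u-iu\tilde J)+iu(\tilde J-K-g),
\]
and $|\nabla u-iu\tilde J|\le C|\nabla q|+C\mathbf 1_\Omega$. The proposition follows from \eqref{CZ} and \eqref{K0}. \qed

\appendix
\section{Far field estimates: proof of Lemma \ref{far}}\label{appA}

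Fix $T$ and write $A=A^T$, $\hat e=\hat e^{\,T}$. Since $\dv A=0$, the equation reads
\[
u_t=\nabla_A\cdot\nabla_Au+2iA\cdot\nabla_Au+(q-|A|^2)u .
\]
Therefore
\[
\partial_t\hat e=\dv(u_t\cdot\nabla_Au)-|u_t|^2+2u_t\cdot(iA\cdot\nabla_Au).
\]
Let $\omega>0$ be a weight with $|\nabla\omega|\le\lambda\omega$. Young's inequality gives
\begin{equation}\label{gron}
\frac d{dt}\int\omega\hat e+\frac1{10}\int\omega|u_t|^2\le\frac59\big(\lambda+2\|A\|_\infty\big)^2\int\omega\hat e .
\end{equation}
To justify the integrated form, use the weights $\omega e^{-\epsilon\langle x\rangle}$ and let $\epsilon\to0$.

Assume $I_d(u_0)\le B$. The maximum principle bounds $|u|$ by $\max\{1,B\}$, and parabolic regularity bounds its derivatives for $t\ge1$. Apply \eqref{gron} on $[0,3]$ with $T=1$ and $\omega=\ln^{40}(2+|x|)$. This bounds $\int\omega\hat e^{\,1}$ at time $3$. We have $\hat e^{\,T}=\hat e^{\,1}$ for $|x|\ge\sqrt T$, and $\hat e^{\,T}\le2\hat e^{\,1}+C\langle x\rangle^{-2}$ for $|x|\le\sqrt T$. So \eqref{H} follows.

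Now assume \eqref{H}, and take
\[
\lambda=\frac\mu{\sqrt T},\qquad\omega=\exp\big(\lambda\min\{|x|,\mu\sqrt T\}\big).
\]
Then $\omega\le e^\mu$ in $B_{\sqrt T}$, and $\omega\le e^{\mu^2}\le(\ln T)^{40}$ everywhere. So $\int\omega\hat e\lesssim e^\mu\ln T$ at time $t_0$. Moreover
\[
\tfrac59\big(\lambda+2\|A\|_\infty\big)^2T\le\tfrac59(\mu+C)^2\le\tfrac35\mu^2+C .
\]
By \eqref{gron} and Gronwall's inequality,
\[
\sup_{t_0\le t\le T}\int\omega\hat e+\int_{t_0}^T\!\!\int\omega|u_t|^2\lesssim e^{3\mu^2/5+\mu}\ln T .
\]
For $|x|\ge\mu\sqrt T$ we have $\omega=e^{\mu^2}$. Since $e^{-2\mu^2/5+\mu}\lesssim e^{-\mu^2/3}$, the lemma follows. \qed

\end{document}
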